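# The Cartan determinant conjecture in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every split finite-dimensional algebra of finite global dimension over a field of characteristic two has Cartan determinant +1. We also prove the dg analogue. Over an arbitrary field, we prove the conjecture for split algebras that are Morita equivalent to their opposites.

## 1. Introduction

Let $A$ be a finite-dimensional algebra over a field $k$. We assume that $A$ is *split*, meaning that $A/\operatorname{rad}A$ is a product of matrix algebras over $k$. This is automatic if $k$ is algebraically closed. If $P_1,\dots,P_n$ are the indecomposable projectives, the Cartan matrix is $C_A=(\dim\operatorname{Hom}(P_i,P_j))$.

Eilenberg [Ei] proved in 1954 that finite global dimension implies $\det C_A=\pm1$. The **Cartan determinant conjecture** says that the sign is always positive.

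**Previous results.** The conjecture is known for the following classes:

- algebras of global dimension two [Za];
- positively graded algebras [Wi], and certain monoid-graded algebras [Sa];
- serial algebras [BFVZ];
- Cartan filtered algebras, including those with radical cube zero [FZ];
- quasi-hereditary algebras [BF] and cellular algebras [KX];
- most recently, centralizer matrix algebras [CX] and representation-finite algebras [En, CG].

Liu, Shen and Zhang ask the same question for smooth finite-dimensional dg algebras [LSZ, Question 1.3], and prove a positivity statement for many projective varieties. To my knowledge, there was no field over which the conjecture was known for all split algebras.

**New results.**

**Theorem A.** *If $\operatorname{char}k=2$, every split finite-dimensional $k$-algebra of finite global dimension has $\det C_A=1$.*

This follows from a statement about dg algebras. Write $\chi(X,Y)=\sum_i(-1)^i\dim\operatorname{Ext}^i(X,Y)$.

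**Theorem B.** *Let $\operatorname{char}k=2$, let $A$ be a smooth proper dg $k$-algebra, and let $X_1,\dots,X_n$ be perfect $A$-modules. Put $C=(\chi(X_i,X_j))$. If $\det C=\pm1$ and $\sum_i\dim\mathrm{HH}_i(A)=n$, then $\det C=1$.*

In particular, [LSZ, Question 1.3] has a positive answer in characteristic two (§5).

**Theorem C.** *Over any field, a split finite-dimensional algebra $A$ of finite global dimension that is $k$-linearly Morita equivalent to $A^{\rm op}$ has $\det C_A=1$.*

I do not settle the conjecture for general algebras in characteristic different from two, or for non-split algebras.

**Method.** Our use of the radical resembles the strategy of Xi and Zhang [XZ] for Keller's conjecture. They write a basic algebra as $A=E\oplus J$, with $J$ the radical, and regard the multiplication of $J$ as a nilpotent twist of a model that depends only on the radical quiver. They compute in that model, and nilpotence keeps the comparison map an equivalence.

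We work with traces instead of $B_\infty$-algebras. Nilpotence of $J$ makes $E\to A$ an equivalence on the traces we need. What remains of $A$ is its radical quiver, whose adjacency matrix is $C_A-1$. This quiver lifts to the sphere spectrum $\mathbb S$ whether or not $A$ does, so the sign of $\det C_A$ becomes an element of $\pi_1\mathbb S=\{0,\eta\}$.

Two further steps finish the proof. A quarter turn of a torus shows that a refinement of this element has the form $c+\theta c$ (§2). In characteristic two, a $\theta$-invariant functional still detects $\eta$ (§4).

The first step refines the symmetry of secondary traces of Ben-Zvi and Nadler [BZN]. It is motivated by the cobordism hypothesis, which we do not use. The ring in the second step is a form of covering homology [BCD].

## 2. Rotating a double trace

Call a symmetric monoidal ∞-category $\mathcal V$ *rigid* if all its objects are dualizable. The trace of the monodromy is then a map
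$$\operatorname{tr}:\operatorname{Map}(S^1,\mathcal V^{\simeq})\to\operatorname{End}_{\mathcal V}(1).$$
An automorphism $U$ of a local system on $S^1$ is a loop in the source. Write $\lambda(U)\in\pi_1\operatorname{End}_{\mathcal V}(1)$ for its image. The map $\lambda$ is a homomorphism and commutes with symmetric monoidal functors. If $\mathcal V$ is stable, $\operatorname{End}_{\mathcal V}(1)$ is an infinite loop space, and we identify its fundamental groups at all base points.

Let $\mathcal C$ be a symmetric monoidal $(\infty,2)$-category *with duals*: every object is dualizable and every 1-morphism has both adjoints. Assume that $\mathcal V=\operatorname{End}_{\mathcal C}(1)$ is stable, and put $\Omega=\operatorname{End}_{\mathcal V}(1)$.

Let $T=S^1\times S^1$, with quarter turn $q(s,t)=(-t,s)$. Taking traces along the first circle gives a symmetric monoidal functor
$$H:\operatorname{Fun}(T,\mathcal C)\to\operatorname{Fun}(S^1,\mathcal V),$$
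natural in $\mathcal C$ [HSS, §2]. Write $f^L$ for the left adjoint of $f$.

**Proposition 1.** *Let $\theta$ be a symmetric monoidal automorphism of $\mathcal C$. Let $f:e\to a$ be an arrow of $\operatorname{Fun}(T,\mathcal C)$ with $\theta\circ f\circ q\simeq f$ as arrows. If $H(f)$ is an equivalence, then so is $H(f^Lf)$, and*
$$\lambda\big(H(f^Lf)\big)\in(1+\theta)\,\pi_1\Omega .$$

*Proof.* **Step 1: squares.** Let $\mathbb D=\operatorname{Sq}(\mathcal C)$ be the double ∞-category of lax squares [LR]. It is a bisimplicial space, and $\mathbb D_{i,j}$ is the space of lax grids of width $i$ and height $j$. The 2-cell of a square points from its upper right corner to its lower left corner. The tensor product of $\mathcal C$ makes $\mathbb D$ a commutative monoid.

Every row $\mathbb D_{\bullet,j}$ and every column $\mathbb D_{i,\bullet}$ is a rigid symmetric monoidal ∞-category. For index $0$ it is the underlying ∞-category of $\mathcal C$. For index $1$ it is the lax or oplax arrow category, in which an arrow between dualizable objects that has both adjoints is dualizable [HSS, §2; JFS, §7]. The other cases follow from the Segal condition, since limits of rigid categories are rigid.

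**Step 2: mates.** Define the rotation of a bisimplicial space by $\mathbb E^r([i],[j])=\mathbb E([j],[i]^{\rm op})$. Let $\mathcal C_h\to\mathbb D\leftarrow\mathcal C_v$ be the horizontal and vertical copies of $\mathcal C$. Then $(\mathcal C_h)^r=\mathcal C_v$, so there is a map $\mathcal C_v\to\mathbb D^r$.

We use the following theorem of Loubaton and Ruit [LR, §1.4]:

> For a double ∞-category $\mathbb E$, restriction $\operatorname{Map}(\operatorname{Sq}\mathcal C,\mathbb E)\to\operatorname{Map}(\mathcal C_v,\mathbb E)$ is a monomorphism. Its image consists of the functors that send every arrow to a vertical arrow admitting a companion.

A companion of $g$ in $\mathbb D^r$ is an arrow $g'$ in the opposite direction, with 2-cells $g'g\Rightarrow1$ and $1\Rightarrow gg'$ satisfying the triangle identities. Thus it is a left adjoint of $g$. Our map therefore extends uniquely to
$$m:\mathbb D\to\mathbb D^r .$$
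By uniqueness, $m$ is natural among $(\infty,2)$-categories with adjoints. Since $\operatorname{Sq}$ preserves products, $m$ is a map of commutative monoids and commutes with $\theta$. It has three properties.

- **(a)** It is the identity on the space of objects.
- **(b)** It sends a vertical $g$ to the horizontal $g$, and a horizontal $g$ to the vertical $g^L$. So $m^2$ acts on vertical arrows by $g\mapsto g^L$. By naturality, the same holds for $T$-families of arrows.
- **(c)** It induces the identity on the space $\Omega$ of squares whose boundary is constant at $1$. Indeed, these squares lie in $\mathcal C_v$, where $m$ reads the same 2-cell in $\mathcal C_h$.

**Step 3: the double trace.** For simplicial commutative monoids $I,I'$ in spaces, put
$$\langle I,I'\rangle=\operatorname{Map}\big(([i],[j])\mapsto I_i\otimes I'_j,\ \mathbb D\big),$$
where $\otimes$ is the tensor product of commutative monoids [GGN]. By adjunction,
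$$\langle I,I'\rangle=\operatorname{Map}\big(I',[j]\mapsto\operatorname{Map}(I,\mathbb D_{\bullet,j})\big),$$
and symmetrically. Composition with $\theta m$ gives natural maps $\langle I,I'\rangle\to\langle I',I^{\rm op}\rangle$.

Consider the following diagram $P\to B\leftarrow F$ of simplicial commutative monoids.

- $P$ is constant on the free commutative monoid on the space $S^1$.
- $B$ is the free rigid symmetric monoidal ∞-category on an object with an automorphism $u$, viewed as a complete Segal space.
- $F$ corepresents endomorphisms of the unit, and $F\to B$ classifies $\operatorname{tr}(u)$.

By Step 1, restriction from $B$ to $P$ is an equivalence in either variable of $\langle-,-\rangle$. We obtain maps
$$\operatorname{Map}(T,\mathcal C^\simeq)=\langle B,B\rangle\xrightarrow{\ H\ }\langle F,B\rangle=\operatorname{Map}(S^1,\mathcal V^\simeq)\xrightarrow{\ \operatorname{tr}\ }\langle F,F\rangle=\Omega .$$
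Call the composite $Z$.

The diagram $P\to B\leftarrow F$ is equivalent to its opposite. Indeed, $B^{\rm op}$ is free on $u^{\rm op}$, and the trace of $u^{\rm op}$ is $\operatorname{tr}(u)^{\rm op}$. On $P$ this equivalence reflects the circle. Fix such an equivalence. Then $\theta m$ induces maps
$$\rho:\langle I,I'\rangle\to\langle I',I\rangle,$$
natural for $I,I'$ in the diagram. In particular $Z\rho\simeq\rho Z$. By (a), $\rho(x)=\theta xq$ on $\operatorname{Map}(T,\mathcal C^\simeq)$. By (c), $\rho\simeq\theta$ on $\Omega$.

The square $\rho^2$ preserves the order of the two variables, so it commutes with $H$ and $\operatorname{tr}$ separately. These two homotopies compose to the homotopy $Z\rho^2\simeq\rho^2Z$ obtained by using $Z\rho\simeq\rho Z$ twice, because all of them are instances of the same naturality.

Now let $P_j$ be the free simplicial commutative monoid on $S^1\times\Delta^j$. As $j$ varies, $\langle B,P_j\rangle\to\langle F,P_j\rangle$ is the functor $H$ of [HSS], written as a map of complete Segal spaces. Hence $\rho^2$ extends to *contravariant* endofunctors $\sigma$ of $\operatorname{Fun}(T,\mathcal C)$ and $\operatorname{Fun}(S^1,\mathcal V)$, with $H\sigma\simeq\sigma H$. By (b),
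$$\sigma(f)=(\theta^2fq^2)^L. \tag{1}$$

**Step 4: the loop.** The equivalence $\theta fq\simeq f$ gives paths $\epsilon:\rho e\to e$ and $\alpha:\rho a\to a$. For a path $\gamma:Ze\to Za$, define another such path by
$$\rho\cdot\gamma=Z\alpha\circ\rho(\gamma)\circ(Z\epsilon)^{-1}.$$

Let $\varphi:He\to Ha$ be the path given by the equivalence $H(f)$, and take $\gamma=\operatorname{tr}\varphi$. Write $\gamma=(\rho\cdot\gamma)\circ c$ with $c\in\pi_1\Omega$. Applying the operation again gives $\rho\cdot\gamma=(\rho\cdot\rho\cdot\gamma)\circ\theta c$. Thus
$$(\rho\cdot\rho\cdot\gamma)^{-1}\circ\gamma=c+\theta c. \tag{2}$$

By Step 3, $\rho\cdot\rho\cdot\gamma=\operatorname{tr}\varphi'$. Here $\varphi'$ is the path $\rho^2(\varphi)$, with its ends identified using $\epsilon\circ\rho\epsilon$ and $\alpha\circ\rho\alpha$. Since $\sigma$ reverses arrows, $\rho^2(\varphi)$ corresponds to the inverse of the arrow $\sigma H(f)=H(\sigma f)$. By (1) and (a), these identifications of the ends turn $\sigma f$ into $f^L$.

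So $H(f^L)$ is invertible, and $\varphi'$ corresponds to $H(f^L)^{-1}$. The left side of (2) is therefore $\lambda(H(f^Lf))$. ∎

## 3. Norms over the torus

Applied directly to dg algebras over $k$, Proposition 1 gives no information, because $\Omega=k$ is discrete. We therefore change the coefficients.

Let $G=(\mathbb Z/2)^2$, and let $T=B\mathbb Z^2\to BG$ be reduction modulo $2$. For a subgroup $\Gamma\subseteq G$, let $T_\Gamma\to T$ be the corresponding covering with deck group $G/\Gamma$. Every $T_\Gamma$ is a torus.

We use the following result [BH, §9]. Genuine equivariant spectra form a functor from spans of finite groupoids to symmetric monoidal ∞-categories and functors preserving sifted colimits. Pullback is restriction, pushforward along a covering is the norm, and pushforward along $BG\to B(G/\Gamma)$ is the geometric fixed point functor $\Phi^\Gamma$.

Thus each $x\in T$ gives a norm $N_x:\mathrm{Sp}\to\mathrm{Sp}^G$, coherently in $x$. Moreover $\Phi^\Gamma N_xM$ is the tensor power of $M$ indexed by the fibre $(T_\Gamma)_x$.

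For a connective $E_\infty$-ring $Q$ and a space $Y$, write $Q^{\otimes Y}$ for the colimit of the constant $Y$-diagram in $E_\infty$-rings. Define
$$R(Q)=\operatorname*{colim}_{x\in T}N_xQ\in\operatorname{CAlg}(\mathrm{Sp}^G).$$
Then $\Phi^\Gamma R(Q)=Q^{\otimes T_\Gamma}$, with the deck action of $G/\Gamma$. Also $R(\mathbb S)$ is the $G$-sphere. There is a $T$-family of symmetric monoidal functors preserving sifted colimits,
$$\mathcal N_x:\operatorname{Mod}_Q\to\operatorname{Mod}_{R(Q)},\qquad M\mapsto R(Q)\otimes_{N_xQ}N_xM .$$

Such functors act on the Morita $(\infty,2)$-categories of algebras and bimodules [Ha]. Let $\mathcal C_Q$ be the largest subcategory with duals in the Morita category of $\operatorname{Mod}_{R(Q)}$. For $\mathcal C_Q$, the category $\mathcal V$ consists of the dualizable $R(Q)$-modules, and $\Omega=\Omega^\infty R(Q)^G$.

Smooth proper $Q$-algebras and $Q$-perfect bimodules form a category with duals [Lu, §4.6.4]. So a 1-morphism $g$ between such algebras gives an arrow $\mathcal Ng$ of $\operatorname{Fun}(T,\mathcal C_Q)$.

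The quarter turn is an automorphism of the map $T\to BG$. It therefore induces an automorphism $\theta$ of $\mathcal C_Q$ with $\theta\mathcal N_{qx}\simeq\mathcal N_x$, coherently in $x$. Hence
$$\theta\circ\mathcal Ng\circ q\simeq\mathcal Ng. \tag{3}$$
All these constructions are natural in $Q$.

Define symmetric monoidal functors $\operatorname{Mod}_{R(Q)}\to\operatorname{Mod}_Q$ by
$$\Psi^\Gamma=Q\otimes_{Q^{\otimes T_\Gamma}}\Phi^\Gamma(-).$$

**Lemma 2.** *The functors $\Psi^\Gamma$ jointly detect equivalences between dualizable $R(Q)$-modules.*

*Proof.* Suppose that $M$ is dualizable and all $\Psi^\Gamma M$ vanish. The ring $Q^{\otimes T_\Gamma}$ is connective, and its $\pi_0$ is $\pi_0Q$ because $T_\Gamma$ is connected. The module $\Phi^\Gamma M$ is perfect, hence bounded below. Base change to $Q$ preserves its lowest homotopy group, so $\Phi^\Gamma M=0$. Geometric fixed points are jointly conservative, so $M=0$. ∎

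For a smooth proper $Q$-algebra $A$, the trace of the cyclic permutation of $A^{\otimes d}$ is the Hochschild homology of $A$ with coefficients in $A\otimes_A\cdots\otimes_AA$. This is $\mathrm{HH}(A/Q)$. For a 1-morphism $g:A\to A'$, write $\operatorname{Tr}_d(g)$ for the map that $g^{\otimes d}$ induces on these traces.

**Lemma 3.**

1. *At a point of $S^1$, the map $\Psi^\Gamma H(\mathcal Ng)$ is a tensor product of maps $\operatorname{Tr}_d(g)$ with $d\in\{1,2\}$.*
2. *For $\Gamma=1$, the map of local systems $\Psi^1H(\mathcal Ng)$ is $\operatorname{Tr}_2(g)\otimes\operatorname{Tr}_2(g)$, with monodromy exchanging the two factors.*
3. *Let $Q=\mathbb S$, and let $M$ be an $n\times n$ matrix of finite spectra, viewed as a bimodule over the product ring $\mathbb S^{\times n}$. Then $\operatorname{Tr}_d(M)$ is the endomorphism of $\mathbb S^{\oplus n}$ with matrix $(\chi(M_{ij}))$.*

*Proof.* The functor $\Psi^\Gamma\mathcal N_x$ is the tensor power over $Q$ indexed by $(T_\Gamma)_x$, and $H$ is symmetric monoidal. So each component of the preimage of $S^1\times\{t\}$ in $T_\Gamma$ contributes one factor $\operatorname{Tr}_d(g)$, where $d$ is its degree. This proves (1). The covering $T_1$ is the product of the connected double covers of the two circles, which gives (2).

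For (3), use the explicit formula for the trace on 1-morphisms [HSS, §2.1]. The trace of a permutation of the factors of a product of copies of $\mathbb S$ has one summand for each fixed factor. The entry between two such summands is the trace of the induced automorphism of the corresponding entry of the bimodule. Here that is the trace of the cyclic permutation of $M_{ij}^{\otimes d}$, which is $\chi(M_{ij})$. ∎

## 4. Detecting the Hopf element

**Proposition 4.** *Let $k$ be a finite field of characteristic two. There is a homomorphism $w:\pi_1R(k)^G\to k\eta$ with $w\theta=w$, whose composite with $\pi_1R(\mathbb S)^G\to\pi_1R(k)^G$ is restriction to the trivial group,*
$$\pi_1R(\mathbb S)^G\to\pi_1\mathbb S=\mathbb F_2\eta\subseteq k\eta .$$
*In particular, $w$ vanishes on the image of $1+\theta$.*

*Proof.* **Step 1: a lift of $k$.** Let $\Lambda$ be the localization of $\mathbb S[k^\times]$ at the kernel of $\mathbb Z[k^\times]\to k$. Since $|k^\times|$ is odd, $\mathcal O=\pi_0\Lambda$ is a localization of an étale $\mathbb Z$-algebra. It is a discrete valuation ring with $\mathcal O/2=k$. Also $\pi_*\Lambda=\pi_*\mathbb S\otimes\mathcal O$, so $\pi_1\Lambda=k\eta$.

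For a torus $Y$, the map $\Lambda^{\otimes Y}\to\Lambda$ is an equivalence. This can be checked after tensoring with $\mathbb Z$, where it follows from étaleness.

Restriction to the trivial group gives a $\theta$-invariant map
$$\tilde w:\pi_1R(\Lambda)^G\to\pi_1\Lambda^{\otimes T_1}=k\eta.$$
Let $\mathcal I$ be the fibre of $R(\Lambda)\to R(k)$. It suffices to prove that $\pi_1R(\Lambda)^G\to\pi_1R(k)^G$ is onto and that $\tilde w$ kills the image of $\pi_1\mathcal I^G$.

**Step 2: connectivity.** Let $\mathcal I_0$ be the fibre of $\Lambda\to k$. It is connective, with $\pi_0\mathcal I_0=2\mathcal O$. We claim that, for a torus $Y$, the natural map
$$Y_+\wedge\mathcal I_0\to\operatorname{fib}(\Lambda^{\otimes Y}\to k^{\otimes Y}) \tag{4}$$
is bijective on $\pi_0$ and surjective on $\pi_1$.

By Step 1 we may form $k^{\otimes Y}$ over $\Lambda$. Model $Y$ by a simplicial set with one vertex. Filter the ring $k$ by $\Lambda\to k=k=\cdots$, and give $k^{\otimes Y}$ the induced filtration. Its $j$-th layer is the realization of
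$$[p]\mapsto\bigoplus_{S\subseteq Y_p,\ |S|=j}(\Sigma\mathcal I_0)^{\otimes_\Lambda j}.$$
The layers for $j=0,1$ are $\Lambda$ and $Y_+\wedge\Sigma\mathcal I_0$. For $j\ge2$, all terms are $j$-connective and the term with $p=0$ vanishes. These layers are therefore $3$-connective, which proves the claim.

**Step 3: surjectivity.** Order the subgroups of $G$ by increasing size. For any $G$-spectrum $X$, isotropy separation gives a natural finite filtration of $X^G$ with layers $(\Phi^\Gamma X)_{hG/\Gamma}$. Taking homotopy orbits in (4), we see that
$$T_+\wedge\mathcal I_0\to(\Phi^\Gamma\mathcal I)_{hG/\Gamma} \tag{5}$$
is bijective on $\pi_0$ and surjective on $\pi_1$.

So each layer of $\mathcal I^G$ is connective with torsion-free $\pi_0$. Its $\pi_1$ is torsion. Indeed, $H_1(G/\Gamma;2\mathcal O)$ is torsion, and $\pi_1\Phi^\Gamma\mathcal I$ lies in an exact sequence between the $k$-vector spaces $\pi_2k^{\otimes T_\Gamma}$ and $\pi_1\Lambda$. By induction along the filtration, $\pi_0\mathcal I^G$ is torsion-free.

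All layers of $R(k)^G$ have torsion homotopy groups. Hence the boundary map $\pi_1R(k)^G\to\pi_0\mathcal I^G$ is zero, which gives the required surjectivity.

**Step 4: generators of $\pi_1\mathcal I^G$.** By the double coset formula, the restriction of $R(Q)$ to $\Gamma$ is $\operatorname{colim}_{y\in T_\Gamma}N^\Gamma_yQ$, where $N_y^\Gamma:\mathrm{Sp}\to\mathrm{Sp}^\Gamma$ is the norm at $y$. Applying these norms to maps $a:\mathbb S\to Q$ gives a pointed $G/\Gamma$-equivariant map
$$(T_\Gamma)_+\wedge\Omega^\infty Q\to\Omega^\infty R(Q)^\Gamma.$$
Pass to homotopy orbits and apply the transfer $(R(Q)^\Gamma)_{hG/\Gamma}\to R(Q)^G$. This gives
$$\nu_\Gamma:T_+\wedge\Omega^\infty Q\to\Omega^\infty R(Q)^G,$$
natural in $Q$.

The transfer factors through the $\Gamma$-stage of the isotropy filtration. Its projection to the $\Gamma$-layer is induced by $R(Q)^\Gamma\to\Phi^\Gamma R(Q)$. Since $\Phi^\Gamma N_y^\Gamma$ is the identity, the projection of $\nu_\Gamma$ is the canonical map to $\Omega^\infty(Q^{\otimes T_\Gamma})_{hG/\Gamma}$.

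Taking fibres for $\Lambda\to k$ gives maps $T_+\wedge\Omega^\infty\mathcal I_0\to\Omega^\infty\mathcal I^G$ that lift (5). By (5) and induction along the filtration, $\pi_1\mathcal I^G$ is generated by loops $\nu_\Gamma(x,a)$ of two kinds:

- **(i)** $x$ is fixed, and $a$ runs through a loop at $0$;
- **(ii)** $a$ is fixed, with class in $2\mathcal O$, and $x$ runs through a loop in $T$.

**Step 5: $\tilde w$ kills the generators.** The image of $\nu_\Gamma(x,a)$ in $\Omega^\infty\Lambda$ is
$$\sum_{y\in(T_\Gamma)_x}\ \prod_{z\in(T_1)_y}a. \tag{6}$$

For a loop of kind (i) with $\Gamma\ne G$, this is an even multiple of a class in $k\eta$, hence zero. For $\Gamma=G$, it factors through the diagonal $S^1\to(S^1)^{\wedge4}$, hence is again zero.

A loop of kind (ii), with monodromy $g\in G$, permutes the summands and factors of (6). Its class is the value at $g$ of a homomorphism
$$\Sigma_{|\Gamma|}\wr\Sigma_{[G:\Gamma]}\to k\eta .$$
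As the target is abelian, this value depends only on two signs.

The first is the sign of the permutation of the summands. Exchanging two equal summands $b$ gives the class $\eta b$. Here $b=a^{|\Gamma|}\in2\mathcal O$, so this sign contributes zero.

The second is the product of the signs of the permutations inside the summands. It is always $+1$:

- If $g\notin\Gamma$, then $g$ exchanges the summands in pairs, by mutually inverse bijections.
- If $g\in\Gamma\ne G$, the same permutation occurs an even number of times.
- If $\Gamma=G$, translation by $g$ is an even permutation of $G$.

Thus $\tilde w$ kills both kinds of generators. ∎

This is where characteristic two is needed. In any other characteristic, the image of $\pi_1R(\mathbb S)^G$ in $\pi_1R(k)^G$ is zero.

## 5. Proofs of Theorems A and B

**Proof of Theorem B.** We first reduce to a finite field. By [To], a smooth proper dg algebra over a filtered colimit of commutative rings descends to a smooth proper dg algebra at a finite stage. Perfect modules descend too. So $A$ and the $X_i$ are defined over a finitely generated $\mathbb F_2$-subalgebra of $k$.

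After inverting one element, the perfect complexes $\mathrm{HH}(A)$ and $\operatorname{RHom}(X_i,X_j)$ have free cohomology. Specializing at a maximal ideal then preserves $C$ and the hypotheses. We may therefore assume that $k$ is finite. Replacing $A$ by $A\times k^3$, we may also assume $n\ge3$.

Put $E=k^{\times n}$. The modules $X_i$ define a 1-morphism $g:E\to A$. If $g^R$ is its right adjoint, the $E$-bimodule $g^Rg$ is the matrix of complexes $\operatorname{RHom}(X_i,X_j)$. Its left adjoint $g^Lg$ is the transposed matrix of dual complexes.

Each entry of $g^Lg$ is a finite sum of shifts of $k$. Hence $g^Lg\simeq k\otimes M$ for a matrix $M$ of finite wedges of spheres. The integer matrix $U=(\chi(M_{ij}))$ is $C$ or its transpose, so $U\in GL_n(\mathbb Z)$.

By Lemmas 2 and 3, $H(\mathcal NM)$ is an equivalence. Put $f=\mathcal Ng$. Since $\mathcal N$ preserves adjoints, $H(f^Lf)$ is the base change of $H(\mathcal NM)$ from $R(\mathbb S)$ to $R(k)$. So $H(f^Lf)$ is an equivalence, and $H(f)$ has a left inverse.

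Both $\mathrm{HH}(E)$ and $\mathrm{HH}(A)$ have total dimension $n$. By Lemma 3(1), each $\Psi^\Gamma H(f)$ is thus a split injection between complexes whose cohomologies have the same finite total dimension. It is therefore an equivalence. By Lemma 2, so is $H(f)$.

By (3) and Proposition 1, $\lambda(H(f^Lf))$ lies in the image of $1+\theta$. Proposition 4 and Lemma 3(2) now give
$$0=w\big(\lambda(H(f^Lf))\big)=\lambda(U\otimes U)\in\pi_1\mathbb S. \tag{7}$$
Here $U\otimes U$ acts on the local system $\mathbb S^{\oplus n}\otimes\mathbb S^{\oplus n}$ whose monodromy exchanges the factors.

The assignment $U\mapsto\lambda(U\otimes U)$ is a homomorphism $GL_n(\mathbb Z)\to\pi_1\mathbb S$. It factors through the determinant, since $SL_n(\mathbb Z)$ is perfect for $n\ge3$.

To evaluate it on a transposition, compute in spans of finite sets, which map symmetric monoidally to spectra. There the trace of the exchange map on $S\times S$ is its fixed set $S$, naturally in $S$. So the value is the image of a transposition under $B\Sigma_n\to\Omega^\infty\mathbb S$. By the Barratt–Priddy–Quillen theorem, this is $\eta\ne0$.

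Thus $\det C=-1$ would contradict (7). ∎

**Lemma 5** (Keller [Ke]). *Let $A=E\oplus J$ be split basic of finite global dimension over any field, with $E=k^{\times n}$. Then $A$ is smooth, and $\mathrm{HH}_*(E)\to\mathrm{HH}_*(A)$ is an isomorphism.*

*Proof.* Since $J$ is nilpotent, the bimodule $A$ has a finite filtration whose factors are tensor products of a simple left module and a simple right module. These bimodules are perfect, so $A$ is smooth.

By additivity, the identity of $\mathrm{HH}_*(A)$ is the sum of the maps induced by these factors. Each such map passes through $\mathrm{HH}_*(k)=k$, with image in the span of the class of a simple module. So $\mathrm{HH}_*(A)$ has total dimension at most $n$. Since $E$ is a retract of $A$, the lemma follows. ∎

**Proof of Theorem A.** We may assume that $A$ is basic. Apply Theorem B with $X_i=P_i$, using Lemma 5 and Eilenberg's theorem. ∎

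**Corollary 6.** *In characteristic two, let $\mathcal A$ be an admissible subcategory of a proper pretriangulated dg category with a full exceptional collection. Then the Euler form on $K_0(\mathcal A)$ has determinant $1$.*

*Proof.* For the ambient category, $K_0$ is free with unimodular Euler form, and $K_0\otimes k\to\mathrm{HH}_*$ is an isomorphism. These properties pass to semiorthogonal summands, as do smoothness and properness. Apply Theorem B to objects representing a basis of $K_0(\mathcal A)$. ∎

Over an algebraically closed field, the perfect derived category of a smooth finite-dimensional dg algebra is such a subcategory [Or, Corollary 2.20]. This answers [LSZ, Question 1.3] in characteristic two.

## 6. Proof of Theorem C

By Theorem A we may assume $\operatorname{char}k\ne2$. We may also assume that $A=E\oplus J$ is basic, that $A\cong A^{\rm op}$, and, after multiplying by $k^3$, that $n\ge3$. We construct an isomorphism invariant $\delta(A)\in k^\times$ with
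$$\delta(A^{\rm op})=\det(C_A)\,\delta(A). \tag{8}$$

Let $\mathbf K$ be the connective K-theory spectrum of $k$, so $\pi_1\mathbf K=k^\times$. The K-theory space of $E$-bimodules is $\operatorname{End}_{\mathbf K}(\mathbf K^n)$. Composition is $\otimes_E$, which we write as juxtaposition. The trace is $t(M)=\bigoplus_ie_iMe_i$. Consider the points
$$V=[A],\qquad W=[E\otimes^{\mathbf L}_AE].$$

Since $J$ is nilpotent, Quillen's dévissage theorem applies. Inflation along $A\to E$ identifies the K-theory of $E$-bimodules with that of finite-dimensional $A$-$A$-, $E$-$A$- or $A$-$E$-bimodules. A homotopy between maps out of these spectra is therefore determined by its restriction to inflated bimodules. For inflated bimodules, associativity of tensor products gives homotopies
$$\Theta_L:t(W[L])\simeq[A\otimes^{\mathbf L}_{A^e}L],\qquad \Xi_{M,N}:[M]W[N]\simeq[M\otimes_A^{\mathbf L}N].$$
They extend uniquely to all $A$-bimodules $L$, all $E$-$A$-bimodules $M$ and all $A$-$E$-bimodules $N$. The extension of $\Xi$ is compatible with tensoring by $E$-bimodules on the outside.

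We obtain paths
$$r=\Xi_{A,E}:VW\simeq1,\qquad l=\Xi_{E,A}:WV\simeq1,\qquad h:t(WV)\simeq[\mathrm{HH}(A)]\simeq t(1),$$
where $h$ uses $\Theta_A$ and Lemma 5.

The homotopies $\Xi_{A,N}$ and $r[N]$ agree for inflated $N$, hence for all $N$. Similarly $\Xi_{M,A}\simeq[M]l$. Thus
$$rV\simeq\Xi_{A,A}\simeq Vl .$$
This is the triangle identity, so $(V,W,r,l)$ is an adjoint equivalence.

Let $s:t(VW)\simeq t(WV)$ be the flip. The loop $t(l)\circ s\circ t(r)^{-1}$ is then the loop given by conjugating the identity by $V$. Up to orientation, it is $\lambda(V)$ for the constant local system $\mathbf K^n$. As in §5, $\lambda$ is a homomorphism on $GL_n(\mathbb Z)$. It sends a transposition to its determinant $-1\in k^\times$. The class of $V$ is $C_A$ up to transposition, so
$$t(l)\circ s\circ t(r)^{-1}=\det C_A\in k^\times. \tag{9}$$

Define $\delta(A)=h\circ t(l)^{-1}\in k^\times$. It depends only on the isomorphism class of the pair $(A,E)$. All choices of $E$ are conjugate, so it depends only on the isomorphism class of $A$.

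Passing to $A^{\rm op}$ reverses tensor products, exchanges $l$ with $r$, and preserves the identification $\mathrm{HH}(A)\simeq E$. Hence $\delta(A^{\rm op})=h\circ s\circ t(r)^{-1}$, and (9) gives (8).

Since $A\cong A^{\rm op}$, we get $\det C_A=1$ in $k$. As $\det C_A=\pm1$ and $\operatorname{char}k\neq2$, the same holds in $\mathbb Z$. ∎

## References

- [BCD] M. Brun, G. Carlsson, B. Dundas, *Covering homology*, Adv. Math. 225 (2010).
- [BF] W. Burgess, K. Fuller, *On quasihereditary rings*, Proc. AMS 106 (1989).
- [BFVZ] W. Burgess, K. Fuller, E. Voss, B. Zimmermann-Huisgen, *The Cartan matrix as an indicator of finite global dimension for Artinian rings*, Proc. AMS 95 (1985).
- [BH] T. Bachmann, M. Hoyois, *Norms in motivic homotopy theory*, Astérisque 425 (2021).
- [BZN] D. Ben-Zvi, D. Nadler, *Secondary traces*, arXiv:1305.7177.
- [CG] L. Chen, Q. Guo, *The Cartan determinant conjecture for representation-finite Artin algebras*, arXiv:2610.14638.
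- [CX] Z. Chen, C. Xi, *Singular equivalences and homological conjectures*, arXiv:2603.20643.
- [Ei] S. Eilenberg, *Algebras of cohomologically finite dimension*, Comment. Math. Helv. 28 (1954).
- [En] H. Enomoto, *The Cartan determinant conjecture for representation-finite algebras*, arXiv:2608.23132.
- [FZ] K. Fuller, B. Zimmermann-Huisgen, *On the generalized Nakayama conjecture and the Cartan determinant problem*, Trans. AMS 294 (1986).
- [GGN] D. Gepner, M. Groth, T. Nikolaus, *Universality of multiplicative infinite loop space machines*, Algebr. Geom. Topol. 15 (2015).
- [Ha] R. Haugseng, *The higher Morita category of $E_n$-algebras*, Geom. Topol. 21 (2017).
- [HSS] M. Hoyois, S. Scherotzke, N. Sibilla, *Higher traces, noncommutative motives, and the categorified Chern character*, Adv. Math. 309 (2017).
- [JFS] T. Johnson-Freyd, C. Scheimbauer, *(Op)lax natural transformations, twisted quantum field theories, and "even higher" Morita categories*, Adv. Math. 307 (2017).
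- [Ke] B. Keller, *Invariance and localization for cyclic homology of DG algebras*, J. Pure Appl. Algebra 123 (1998).
- [KX] S. König, C. Xi, *When is a cellular algebra quasi-hereditary?*, Math. Ann. 315 (1999).
- [LR] F. Loubaton, J. Ruit, *On the squares functor and the Gaitsgory–Rozenblyum conjectures*, arXiv:2507.07807.
- [LSZ] Y. Liu, Y. Shen, Z. Zhang, *Cartan determinants in algebraic geometry*, arXiv:2609.29598.
- [Lu] J. Lurie, *Higher Algebra*.
- [Or] D. Orlov, *Finite-dimensional differential graded algebras and their geometric realizations*, Adv. Math. 366 (2020).
- [Sa] M. Saorín, *Monoid gradings on algebras and the Cartan determinant conjecture*, Proc. Edinburgh Math. Soc. 41 (1998).
- [To] B. Toën, *Anneaux de définition des dg-algèbres propres et lisses*, Bull. London Math. Soc. 40 (2008).
- [Wi] G. Wilson, *The Cartan map on categories of graded modules*, J. Algebra 85 (1983).
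- [XZ] C. Xi, J. Zhang, *Keller's conjecture for split finite-dimensional algebras*, arXiv:2609.35363.
- [Za] D. Zacharia, *On the Cartan matrix of an Artin algebra of global dimension two*, J. Algebra 82 (1983).
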